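\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ddim}{\mathrm{Ddim}}
\newcommand{\MF}{\mathrm{MF}}

\begin{document}
\title{Integrality and the optimal range of exponents\\ for the categorical $t$-connection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
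Chen has proved that the categorical $t$-connection of a smooth and proper differential $\Z/2$-graded category over $\C$ is regular singular with quasi-unipotent monodromy. We strengthen both conclusions. The monodromy is conjugate to an integer matrix. If the diagonal dimension is at most $n$, where $n\geq1$, the spectral numbers lie in the open interval $(-n/2,n/2)$, and every rational number in this interval occurs. The proof constructs a Frobenius modulo $p^m$ for large primes $p$, bounds its poles by the length of Hochschild cycles, and lets $p$ tend to infinity.

We then show that neither hypothesis of Chen's theorem can be dropped. For each $\rho<1$, Thompson's group $F$ yields a smooth category and a proper category whose periodic cyclic homologies contain every formal connection with slopes at most $\rho$.
\end{abstract}

\section{Introduction}
\subsection{Main result and motivation}
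Let $\cC$ be a differential $\Z/2$-graded (d$(\Z/2)$g) category over $\C$. The homology $HH^{per}_*(\cC)$ of the complex $(CC_*(\cC)((t)),b+tB)$ carries the \emph{categorical $t$-connection}
\begin{equation}\label{eq:conn}
\nabla_{\partial_t}=\frac{\partial}{\partial t}+\frac{\Gamma}{2t}+\frac{\iota_d}{2t^2}.
\end{equation}
Here $\Gamma$ multiplies a chain $x_0\otimes\cdots\otimes x_\ell$ of \emph{length} $\ell$ by $-\ell$, and $\iota_d=e_d+tE_d$ is Getzler's contraction with the differential of $\cC$. The following theorem settles a conjecture of Katzarkov--Kontsevich--Pantev \cite{KKP}.

\begin{thm}[{Chen \cite[Theorem 1.2]{Che}}]\label{thm:chen}
If $\cC$ is smooth and proper, then \eqref{eq:conn} is regular singular at $t=0$ and its monodromy is quasi-unipotent.
\end{thm}

For the category $\MF(W)$ of matrix factorizations of an isolated singularity, each half of this statement has a classical refinement. The monodromy preserves the integral cohomology of the Milnor fiber. By Malgrange's positivity theorem \cite{Mal}, the exponents of the Brieskorn lattice lie in an interval determined by the number of variables. We prove analogues of both refinements for every smooth proper category.

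Let $V^\alpha\subset HH^{per}_*(\cC)$ be the $\C[[t]]$-lattice generated by the generalized eigenvectors of $\nabla_{t\partial_t}$ with eigenvalue $\geq\alpha$. Let $L$ be the image of the negative cyclic homology $HH^-_*(\cC)$. The \emph{spectral numbers} of $\cC$ are the jumps of the filtration induced by $V$ on $L/tL$.

The number of variables is not a categorical invariant, and its role is taken by the \emph{diagonal dimension} $\Ddim(\cC)$ \cite{BF,EL}. This is the least $n$ for which the diagonal bimodule can be built from an external product of perfect modules using finite sums, shifts, summands and $n$ cones. It is finite when $\cC$ is smooth.

\begin{thm}\label{thm:main}
Let $\cC$ be a smooth and proper d$(\Z/2)$g category over $\C$.
\begin{enumerate}
\item[(i)] On each of the even and odd parts of $HH^{per}_*(\cC)$, the monodromy of \eqref{eq:conn} is conjugate to an integer matrix.
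\item[(ii)] If $n\geq1$ is an integer with $\Ddim(\cC)\leq n$, then
\[
V^{n/2-1}\subset L\subset V^{>-n/2}.
\]
In particular, the spectral numbers lie in $\Q\cap(-n/2,n/2)$.
\end{enumerate}
Conversely, every element of $\Q\cap(-n/2,n/2)$ is a spectral number of some such $\cC$ with $\Ddim(\cC)\leq n$.
\end{thm}

By (i), the characteristic polynomial of the monodromy is a product of cyclotomic polynomials, so the orders of its eigenvalues are bounded in terms of the rank. By (ii), the logarithmic lattice $V^{>-n/2}$ lies between $L$ and $t^{1-n}L$. Hence a gauge transformation with a pole of order at most $n-1$ removes the double pole, whatever the rank.

Part (ii) comes from a statement about individual cycles. It uses the identification $L/tL=HH_*(\cC)$, that is, Hodge-to-de Rham degeneration, which we obtain as a step of the proof.

\begin{thm}\label{thm:pos}
Let $A$ be a smooth and proper d$(\Z/2)$g algebra over $\C$, and let $x\in HH_*(A)$ be represented by a cycle of length $\leq\ell$. Then $x\in V^{0}(L/tL)$ if $\ell=0$, and $x\in V^{>-\ell/2}(L/tL)$ if $\ell\geq1$.
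\end{thm}

\subsection{Methods of proof}
Chen deduces Theorem \ref{thm:chen} from the nilpotence of the $p$-curvature. The same method bounds the Jordan blocks of the monodromy by $\Ddim(\cC)+1$ \cite[Theorem 1.9]{Che}. Nilpotence of $p$-curvature passes to subquotients and does not depend on a lattice, so it cannot give either part of Theorem \ref{thm:main}. We use a Frobenius map modulo $p^m$, for all $m$, and take Theorem \ref{thm:chen} as an input.

Frobenius maps on the cyclic homology of $\Z$-graded algebras go back to Kaledin \cite{Kal} and Petrov--Vaintrob--Vologodsky \cite{PVV}. Like Mathew \cite{Mat} and Rezchikov \cite{Rez}, we obtain ours from topological Hochschild homology, using that the sphere spectrum and $\Z$ agree $p$-locally in a range growing with $p$. The possibility of a similar map modulo $p^m$ for the quantum connection is raised by Pomerleano--Seidel \cite[Section 1]{PS}.

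A $2$-periodic algebra has no bounded range of degrees. We therefore measure connectivity relative to its Whitehead filtration, which is controlled by the length of cycles. The result is a map $\Phi$ that is compatible with the connection and sends a cycle of length $\ell$ to a section with a pole of order at most $p\ell/2+O(1)$.

To return to characteristic zero we pass to an ultraproduct over $p$, in the manner of Ax and Kochen. A form of Birkhoff factorization then shows that $\Phi$ multiplies exponents by $p$, as in Dwork's theory. Dirichlet's theorem gives (i), and the pole estimate gives Theorem \ref{thm:pos}.

\subsection{Smoothness and properness are both needed}
The $p$-curvature is nilpotent for every smooth algebra in odd characteristic \cite[Corollary 4.2]{Che}. This suggests that properness might be superfluous in Theorem \ref{thm:chen}. It is not, and neither is smoothness.

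\begin{thm}\label{thm:counter}
For every $0\leq\rho<1$ there are a smooth d$(\Z/2)$g category $\mathcal S$ and a proper d$(\Z/2)$g category $\mathcal N$ over $\C$, each with a single generator, with the following property. Every finite rank connection over $\C((t))$ with slopes $\leq\rho$ embeds horizontally in $HH^{per}_*(\mathcal S)$ and in $HH^{per}_*(\mathcal N)$.
\end{thm}

Taking $\rho=1/2$, we find irregular subconnections, and regular ones with any prescribed monodromy. These periodic cyclic homologies have infinite rank. We do not know whether Theorem \ref{thm:chen} holds for smooth categories whose periodic cyclic homology has finite rank.

\subsection*{Organization}
Section 2 collects the facts we need about the $t$-connection. Section 3 constructs $\Phi$, and Section 4 studies the limit $p\to\infty$. Section 5 proves Theorems \ref{thm:main} and \ref{thm:pos}. Section 6 proves Theorem \ref{thm:counter}; it depends only on Section 2.1.

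\section{The $t$-connection and the length of cycles}
\subsection{Unfolding the grading}
Let $R\subset\C$ be a subring containing $1/2$. We take all algebras to be free as $R$-modules and use homological degrees. A d$(\Z/2)$g algebra $A$ over $R$ is the same as a dg algebra over $K=R[\beta^{\pm1}]$, where $|\beta|=2$. Write $\HH(A)$ for its Hochschild complex over $K$, with the circle action, and set
\[
L_i(A)=\pi_i\HH(A)^{hS^1}=H_i\big(CC_*(A/K)[[u]],b+uB\big),\qquad |u|=-2,\quad t=u\beta .
\]
This is the negative cyclic homology in parity $i$.

Let $D$ be a degree $0$ derivation of the graded algebra underlying a dg algebra, and suppose that $D$ preserves the base ring. Getzler's Cartan homotopy formula \cite{Get} shows that
\begin{equation}\label{eq:cartan}
\partial_D=u\mathcal L_D+\iota_{[d,D]}
\end{equation}
is a chain map of the negative cyclic complex, and that \emph{$\partial_D$ is null-homotopic if $D$ kills the base ring}.

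Take $D$ to be half the degree, so that $D\beta=\beta$ and $[d,D]=d/2$. Put
\[
\partial=\partial_D,\qquad \vartheta=u^{-1}\partial,\qquad a=\beta\partial=t\vartheta .
\]
On a term $u^kc$ of total degree $i$, with $c$ of length $\ell$, the operator $\mathcal L_D$ is multiplication by $k-\ell/2+i/2$. Comparing with \eqref{eq:conn} gives
\begin{equation}\label{eq:shift}
\vartheta=\nabla_{t\partial_t}+i/2\qquad\text{on }L_i(A)[1/t].
\end{equation}
The operator $a$ preserves $L_i(A)$. Modulo $t$ it is $e_d/2$, which lowers length. Hence $a$ is nilpotent on $\pi_i\HH(A)$ when this module is finitely generated.

\subsection{A Taylor formula}
We recall the crystalline description of the connection. Let $K_2=K\otimes_RK=R[\beta_1^{\pm1},\beta_2^{\pm1}]$. View $A$ as a $K_2$-algebra through the multiplication $K_2\to K$, and let $\HH_2(A)$ be its derived Hochschild complex over $K_2$. The two inclusions $K\to K_2$ give equivariant maps
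\[
j_1,j_2:\HH(A)\to\HH_2(A).
\]
The ring $\pi_*\HH_2(K)^{hS^1}$ is $K\langle y\rangle[[u]]$, where $y$ has degree $2$, has divided powers $y^{[k]}$, and satisfies
\begin{equation}\label{eq:y}
\beta_2=\beta_1(1+uy).
\end{equation}
Base change along $j_1$ gives $\HH_2(A)\simeq\HH(A)\otimes_K\HH_2(K)\simeq\bigoplus_k y^{[k]}j_1\HH(A)$. Let $\pr_k$ be the projection to the $k$-th summand.

\begin{lemma}\label{lem:taylor}
If the $L_i(A)$ are finite free over $R[[t]]$, then $\pr_0j_2=\mathrm{id}$ and $\pr_1j_2=\partial$ on $L_*(A)$.
\end{lemma}
\begin{proof}
The map $\pr_0$ is base change along $K_2\to K$, which gives the first identity.

For the second, compute $\HH_2(A)$ with the model $A'=A\otimes_RK\otimes\Lambda[\eta]$, where $d\eta=\beta_2-\beta_1$. Let $\partial_1$ be the operator \eqref{eq:cartan} of the derivation $D\otimes1\otimes1$. The map $j_1$ is induced by $A\subset A'$, so $\partial_1j_1=j_1\partial$. The derivation kills the second copy of $K$, so $\partial_1j_2=0$.

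The operator $\partial_1$ commutes with $u$ and $\beta_2$, and $\partial_1\beta_1=\beta_1(\partial_1+u)$. As there is no torsion, \eqref{eq:y} gives $\partial_1y=y\partial_1-(1+uy)$. Therefore $\pr_0\partial_1=\partial\,\pr_0-\pr_1$. Apply this to $j_2x$.
\end{proof}

\subsection{The Mukai pairing}
Suppose that $A$ has nonzero finite free homology. Then $\mathrm{End}_K(A)$ is equivalent to a graded matrix algebra, whose Hochschild and cyclic homologies are free on the class $[e]$ of a rank one idempotent. The Mukai pairing between the homologies of $A$ and $A^{op}$ is defined as follows: $\langle x,x'\rangle[e]$ is the image of the external product $x\times x'$ under $A\otimes_KA^{op}\to\mathrm{End}_K(A)$.

For a smooth proper algebra over a field, this pairing is perfect on Hochschild homology \cite{Sh1}. The maps $j_1,j_2$ commute with external products and with algebra maps. So the pairing is flat whenever Lemma \ref{lem:taylor} applies.

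\subsection{Length and diagonal dimension}
\begin{lemma}\label{lem:length}
If $\Ddim(\cC)\leq n$, then $\mathrm{Perf}(\cC)$ has a generator with endomorphism algebra $A$ such that $HH_*(A)$ and $HH_*(A^{op})$ are spanned by cycles of length $\leq n$.
\end{lemma}
\begin{proof}
By the proof of \cite[Theorem 6.15]{Che}, we can choose the generator so that the diagonal is built from the free bimodule using $n$ cones. Let $\mathrm{Bar}$ be the bar resolution of $A$. Each map $\mathrm{Bar}/\mathrm{Bar}_{\leq k-1}\to\mathrm{Bar}/\mathrm{Bar}_{\leq k}$ is zero on homology. By the ghost lemma \cite[Lemma 6.12]{Che}, the composite $A\simeq\mathrm{Bar}\to\mathrm{Bar}/\mathrm{Bar}_{\leq n}$ vanishes in the derived category of bimodules. Thus $\mathrm{Bar}_{\leq n}\to A$ has a section. Tensoring with the diagonal gives the claim for $A$, and reversing chains gives it for $A^{op}$.
\end{proof}

\section{A Frobenius at large primes}
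In this section and the next, $R=\Z[1/N]$ with $N$ even. To \emph{enlarge} $R$ is to invert finitely many more primes.

\subsection{Filtered algebras}
We use decreasing filtrations indexed by $\delta\Z$, where $1/\delta$ is a positive integer. A filtered spectrum $X$ is \emph{$r$-connective} if $\pi_i\Fil^wX=0$ for $i<w+r$. Connectivities add under tensor products.

Unless stated otherwise, $K$, $K_2$ and $A$ carry the Whitehead filtration $\Fil^w=\tau_{\geq w}$. Call a filtration on $A$ \emph{admissible} if it makes $A$ a $(-1)$-connective filtered $K$-algebra, and the identity of $A$ lifts to a map of filtered $K$-algebras from the Whitehead filtration. The $k$-th term of the cyclic bar construction is then $(-k-1)$-connective, so $\HH(A)$ is $(-1)$-connective.

\begin{lemma}\label{lem:rad}
Let $A$ be proper over $R$. After enlarging $R$, there are $\delta>0$ and an admissible filtration with the following property. A class $x\in\pi_i\HH(A)\otimes\Q$ of length $\leq\ell$ comes from $\Fil^{i-\ell}$, and from $\Fil^{i-\ell+\delta}$ if $\ell\geq1$.
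\end{lemma}
\begin{proof}
Enlarge $R$ so that $A$ has a minimal $A_\infty$-model $(H,m_2,m_3,\dots)$ that is finite free over $K$. Let $J\subset H$ be the preimage of the graded radical of $H\otimes\Q$, and choose $\nu$ with $J^\nu=0$. We may assume that all $J^k/J^{k+1}$ are free. Set $\delta=1/(3\nu)$, and place the degree $s$ part of $J^k$ in filtration $s+k\delta$.

The product $m_2$ respects this filtration. The filtration of a nonzero element exceeds its degree by less than $1/3$. For $j\geq3$ the operation $m_j$ raises degree by $j-2\geq j/3$, so it respects the filtration too. We obtain a filtered $A_\infty$-algebra, hence an admissible filtration.

A chain of length $k$ and total degree $i$ lies in $\Fil^{i-k}$, which proves the first claim. Now let $\ell\geq1$, and let $x_\ell$ be the length $\ell$ component of a cycle representing $x$. Its image is a Hochschild cycle of the semisimple graded algebra $(H/J)\otimes\Q$, and hence a boundary. After subtracting the boundary of a chain of length $\ell+1$, we may assume that each term of $x_\ell$ has a factor in $J$. The cycle then lies in $\Fil^{i-\ell+\delta}$.
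\end{proof}

\subsection{The relative Frobenius}
Fix a prime $p\geq5$ not dividing $N$, and localize at $p$. We use three facts.
\begin{enumerate}
\item[(T1)] For a filtered ring spectrum $A$, the cyclotomic Frobenius refines to equivariant maps
\[
\Fil^w\THH(A)\to(\Fil^{pw}\THH(A))^{tC_p},
\]
which are natural and lax symmetric monoidal. See \cite[Chapter III]{NS}, \cite[Appendix A]{AMMN} and \cite[Section C.5]{HW}.
\item[(T2)] For an $E_\infty$-algebra $P$, equivariant $E_\infty$-maps out of $\THH(P)$ are the same as $E_\infty$-maps out of $P$ \cite[Section IV.2]{NS}.
\item[(T3)] For a chain complex $Y$ with circle action, $Y^{tC_p}\simeq Y^{tS^1}/p$ \cite[Lemma IV.4.12]{NS}.
\end{enumerate}
Let $P$ be the free filtered $E_\infty$-ring on a class $\beta$ of degree $2$ and filtration $2$, with $\beta$ inverted. It maps to $K$. Put
\[
\HH_{\mathbb S}(A)=\Z_{(p)}\otimes_{\mathbb S}\THH(A/P).
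\]

\begin{lemma}\label{lem:frob}
Give $A$ an admissible filtration.
\begin{enumerate}
\item[(a)] The fiber of $\HH_{\mathbb S}(A)\to\HH(A)$ is $p$-connective.
\item[(b)] There are natural, lax monoidal, $\Z$-linear equivariant maps
\[
\varphi:\Fil^w\HH_{\mathbb S}(A)\to(\Fil^{pw}\HH(A))^{tC_p}.
\]
On homotopy fixed points they send $\beta$ to $c\beta^pu^{p-1}$, where $c=\pm1$.
\end{enumerate}
The same holds for $\HH_2$, with $P\otimes P$ in place of $P$, compatibly with $j_1$ and $j_2$.
\end{lemma}
\begin{proof}
(a) We have $\Fil^w(\Z_{(p)}\otimes P)=\bigoplus_{2k\geq w}\Sigma^{2k}C_*(B\Sigma_\infty;\Z_{(p)})$. The $p$-local homology of $\Sigma_\infty$ vanishes in degrees $0<i<2p-3$. So the fiber of $\Z_{(p)}\otimes P\to K$ is $(2p-3)$-connective. The fiber of $\Z_{(p)}\otimes_{\mathbb S}\Z_{(p)}\to\Z_{(p)}$ is $(2p-2)$-connective.

Now $\HH_{\mathbb S}(A)$ is the Hochschild complex of $\Z_{(p)}\otimes_{\mathbb S}A$ over $\Z_{(p)}\otimes P$. On the $k$-th term of the cyclic bar construction, our map therefore has $(2p-4-k)$-connective fiber. After realization the fiber is $(2p-4)$-connective.

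(b) Let $K'$ be the filtered ring $w\mapsto(\Fil^{pw}K)^{tC_p}$. By (T1) we have an equivariant map $\THH(P)\to\THH(K)\to K'$. By (T2) it is determined by the image of $\beta$ in $\pi_2\Fil^2K'$. This image is the Tate-valued Frobenius of $\beta$. Since $K$ is strictly commutative, it equals $\beta^p$ times the Euler class of the reduced complex regular representation of $C_p$, that is, $c\beta^pu^{p-1}$.

The same expression defines an invertible class in $K'^{\,hS^1}$. It gives an equivariant map $P\to K'$, for the trivial action on $P$. By (T2) again, $\THH(P)\to K'$ factors through this map. Fix such a factorization. Then $\THH(A)\to\HH(A)^{tC_p}$ extends to $\THH(A)\otimes_{\THH(P)}P=\THH(A/P)$, and we extend it $\Z$-linearly.

For $\HH_2$, use the coproduct of two copies of the chosen factorization.
\end{proof}

For a complex $X$ with circle action, write $X^{[m]}=X^{hS^1}/u^m$. This functor is the limit over $\C P^{m-1}\subset BS^1$, so it is lax monoidal and commutes with colimits. The generator of $H^2(B(S^1/C_p))$ pulls back to $pu$. Hence (T3) gives, by induction on $m$,
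\[
(Y^{tC_p})^{[m]}\simeq Y^{tS^1}/p^m .
\]
Let $x\in\pi_i\HH(A)^{[m]}$. It comes from $\pi_i(\Fil^w\HH(A))^{[m]}$ for some $w$ independent of $p$. For $p>i-w+2m$, Lemma \ref{lem:frob}(a) lifts this representative uniquely to $\pi_i(\Fil^w\HH_{\mathbb S}(A))^{[m]}$. Applying $\varphi$, we obtain
\[
\Phi x\in\pi_i\big(\HH(A)^{tS^1}/p^m\big).
\]
Two representatives of $x$ agree in some $\Fil^{w'}$, so they give the same $\Phi x$ for almost all $p$. Clearing denominators defines $\Phi$ on rational classes.

\emph{From now on, every statement about $\Phi$ is asserted for all $p$ outside a finite set, which depends on $m$ and on the finitely many classes involved.} With this convention, $\Phi$ is additive and compatible with change of $m$. It commutes with algebra maps, external products, $j_1$ and $j_2$. Setting $q=ct^p$, we have
\begin{equation}\label{eq:phi}
\Phi(u)=pu,\qquad\Phi(\beta)=c\beta^pu^{p-1},\qquad\Phi(t)=pq .
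\end{equation}

\begin{lemma}\label{lem:pole}
Suppose that $x\in\pi_i\HH(A)^{[m]}\otimes\Q$ comes from $\Fil^w$ for an admissible filtration. Then for every integer $k\leq(pw-i)/2$, the class $t^{-k}\Phi x$ lies in the image of $\pi_i(\HH(A)^{hS^1}/p^m)$.
\end{lemma}
\begin{proof}
By naturality and uniqueness of lifts, $\Phi x$ can be computed with the given filtration. So it comes from $Y^{tS^1}/p^m$, where $Y=\Fil^{pw}\HH(A)$ has no homotopy below degree $pw-1$. The cofiber of $Y^{hS^1}\to Y^{tS^1}$ is $\Sigma^2Y_{hS^1}$, which has none below degree $pw+1$. The class $u^{-k}\Phi x$ has degree $i+2k\leq pw$, so it lifts to $Y^{hS^1}/p^m$.
\end{proof}

\subsection{The smooth and proper case}
\begin{prop}\label{prop:phi}
Let $A$ be smooth and proper over $R$. After enlarging $R$, the following hold.
\begin{enumerate}
\item[(a)] $L_i(A)$ is finite free over $R[[t]]$, with $L_i(A)/t=\pi_i\HH(A)$.
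\item[(b)] $\Phi$ sends a basis of $L_i(A)$ to a basis of $L_i(A)[1/t]/p^m$ over $(\Z/p^m)((t))$.
\item[(c)] $\Phi(ax)=q\,\vartheta\Phi(x)$ for $x\in L_i(A)$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $A\neq0$, that the homologies of $A$ and $\HH(A)$ are free, and that the Mukai pairing is perfect. Homotopy transfer replaces the negative cyclic complex by a complex $(HH_*(A)[[t]],d_{eq})$, compatibly with reduction modulo $p$.

The class $[e]$ of Section 2.3 comes from an algebra map $K\times K\to\mathrm{End}_K(A)$. Since $\Phi$ is unital and commutes with the two projections $K\times K\to K$, it fixes $[e]$. Thus $\Phi$ commutes with the pairing. If $\bar x_j$ and $\bar x_j^\vee$ are dual bases of $HH_*(A)$ and $HH_*(A^{op})$, then for $m=1$
\begin{equation}\label{eq:dual}
\langle\Phi\bar x_j,\Phi\bar x_k^\vee\rangle=\delta_{jk}.
\end{equation}
So the homology of $(HH_*(A)((t))/p,d_{eq})$ has the same dimension over $\mathbb F_p((t))$ as the complex itself. Hence $d_{eq}\equiv0$ modulo almost all primes, and $d_{eq}=0$. This proves (a), and (b) for $m=1$. Nakayama's lemma gives (b) for all $m$.

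For (c), apply $\Phi$ to \eqref{eq:y} with precision $m+1$. This gives $1+pu\Phi(y)=(1+uy)^p$. With precision $m$, therefore, $\Phi(y)$ is $y$ plus a combination of the $y^{[k]}$ with $k\geq2$.

By Lemma \ref{lem:taylor}, in $\pi_*\HH_2(A)^{[m]}\otimes\Q$ we have a finite sum $j_2x=\sum_ky^kj_1(x_k)/k!$ with $x_1=\partial x$. Apply $\Phi$ and then $\pr_1$. Using Lemma \ref{lem:taylor} again, we get $\partial\Phi x=\Phi\partial x$. Multiplying by $\Phi(\beta)$ gives (c).
\end{proof}

\section{The limit $p\to\infty$}
Keep $A$ as in Proposition \ref{prop:phi}, and fix $i\in\{0,1\}$. Write $L_R=L_i(A)$, let $\mu$ be its rank, and put $L=L_R\otimes_{R[[t]]}\Q[[t]]$ and $E=L[1/t]$.

By Theorem \ref{thm:chen}, the eigenvalues of $\vartheta$ on $E$ lie in $\frac1M\Z$ for some $M$. Let $E_\gamma$ be the generalized eigenspaces, and let $N_\gamma$ be the nilpotent operator $\vartheta-\gamma$ on $E_\gamma$. Multiplication by $t$ identifies $(E_\gamma,N_\gamma)$ with $(E_{\gamma+1},N_{\gamma+1})$. In this section we index $V$ by the eigenvalues of $\vartheta$, so that $V^\gamma=\prod_{\gamma'\geq\gamma}E_{\gamma'}$.

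Our goal is the following.

\begin{thm}\label{thm:Q}
\begin{enumerate}
\item[(a)] If $b$ is prime to $M$, then $N_\gamma$ and $N_{b\gamma}$ have the same Jordan type for all $\gamma\in\frac1M\Z$.
\item[(b)] If the class of $x\in L$ in $L/tL$ comes from $\Fil^w$ for an admissible filtration, then $x\in V^{w/2}+tL$.
\end{enumerate}
\end{thm}

\subsection{Transporting the $V$-filtration}
By Dirichlet's theorem, we can fix a nonprincipal ultrafilter on the set of primes $p\equiv b\pmod M$. Let $\cO$ be the inverse limit over $m$ of the ultraproducts of the rings $\Z/p^m$. It is a complete discrete valuation ring containing $\Q$, with uniformizer $\varpi=(p)_p$. Let $\mathcal R$ be the $\varpi$-adic completion of $\cO((q))$. Using the homomorphism $t\mapsto\varpi q$, define
\[
\cE=L\otimes_{\Q[[t]]}\mathcal R,\qquad
\vartheta(x\otimes f)=ax\otimes q^{-1}f+x\otimes\varpi q\,\partial_qf .
\]

\begin{prop}\label{prop:U}
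There are an $\mathcal R$-basis $g_1,\dots,g_\mu$ of $\cE$ and numbers $\gamma_j'\in[0,1)\cap\frac1M\Z$ such that the lattices
\[
U^\gamma=\bigoplus_jq^{\lceil\gamma-\gamma_j'\rceil}\cO[[q]]\,g_j
\]
are stable under $\vartheta$ and have the following properties.
\begin{enumerate}
\item[(a)] For $\gamma\in\frac1M\Z$, there is an isomorphism $\gr_U^\gamma\cong E_{b\gamma}\otimes\cO$ under which $\vartheta=\varpi\gamma+N_{b\gamma}$.
\item[(b)] For $x$ as in Theorem \ref{thm:Q}(b), we have $x\otimes1\in U^{w/2}+\varpi\cE$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a Jordan basis of $\bigoplus_{0\leq\gamma<1}E_\gamma$. Truncate the coordinates of its elements, in a basis of $L_R$, at a high power of $t$. This gives elements $f_j\in V^{\gamma_j}$ with the same leading terms. After enlarging $R$, they form a basis of $L_R[1/t]$ over $R((t))$.

Giving $t^kf_j$ order $k+\gamma_j$ defines the filtration $V$ on $E^{(p)}=L_R[1/t]/p^m$. It is stable under $\vartheta$, which acts on $\gr_V^\gamma$ as $\gamma+N_\gamma$. This operator is nilpotent if $\gamma\in\frac pM\Z$, and invertible otherwise.

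The quotients $V^\gamma/V^{\gamma'}$ are finite, so $\vartheta^{k!}$ converges to an idempotent. Let $E^0$ be its kernel, the summand on which $\vartheta$ is topologically nilpotent. Since $\vartheta q=q(\vartheta+p)$, this summand is a module over $(\Z/p^m)((q))$.

Let $\gamma_j'\in[0,1)\cap\frac1M\Z$ be defined by $b\gamma_j'\equiv\gamma_j\pmod{\Z}$. Let $g_j$ be the $E^0$-component of $t^{p\gamma_j'-\gamma_j}f_j$. Looking at leading terms shows that the $g_j$ form a basis of $E^0$ over $(\Z/p^m)((q))$, and a basis of $E^{(p)}$ over $(\Z/p^m)((t))$. The filtration $V^{p\gamma}\cap E^0$ is spanned by the $q^kg_j$ with $k+\gamma_j'\geq\gamma$. On its graded pieces, $\vartheta$ acts as $p\gamma+N_{b\gamma}$.

Let $x_1,\dots,x_\mu$ be a basis of $L_R$, and let $\mathbf a(t)$ be the matrix of $a$ in this basis. By \eqref{eq:phi} and Proposition \ref{prop:phi}, the $\Phi x_j$ form a basis of $E^{(p)}$ in which $\vartheta$ has matrix $q^{-1}\mathbf a(pq)$. Modulo $p$, the operator $\vartheta$ is $q$-linear and this matrix is nilpotent. Hence $\Phi x_j\in E^0$. The matrix $Q$ expressing the $\Phi x_j$ in terms of the $g_j$ therefore lies in $GL_\mu\big((\Z/p^m)((q))\big)$.

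For fixed $m$, Lemma \ref{lem:pole} bounds the order of the pole of $Q$ in the variable $q$ independently of $p$. The same lemma for $A^{op}$, together with \eqref{eq:dual}, bounds the pole of $Q^{-1}$ modulo $p$. We can thus take the ultraproduct coefficient by coefficient and let $m\to\infty$. We obtain $Q\in GL_\mu(\mathcal R)$, which we use to define the basis $g_j$ of $\cE$.

The matrix of $\vartheta$ in the basis $g_j$ has no poles, so it also has a limit. The gauge equation relating it to $q^{-1}\mathbf a(pq)$ passes to the limit. This proves the stability of $U^\gamma$, and (a).

For (b), Lemma \ref{lem:pole} shows that $\Phi x$ modulo $p$ has $V$-order at least $pw/2-C$, with $C$ independent of $p$. This order lies in $\frac pM\Z$, so it is at least $pw/2$ for large $p$.
\end{proof}

\subsection{Identifying the transported filtration}
Put $\mathcal K=\cO[1/\varpi]$. We have $\cE[1/\varpi]=\bigoplus_{0\leq\gamma<1}E_\gamma\otimes\mathcal R[1/\varpi]$. Expanding in powers of $q=t/\varpi$, we can write each $z\in\cE$ uniquely as a doubly infinite series $\sum_\gamma z_\gamma$ with $z_\gamma\in E_\gamma\otimes\mathcal K$. In these terms,
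\begin{equation}\label{eq:comp}
(\vartheta z)_\gamma=\varpi(\gamma+N_\gamma)z_\gamma .
\end{equation}

\begin{prop}\label{prop:rigid}
If $z\in U^\gamma$, then $z_{\gamma'}=0$ for $\gamma'<\gamma$. The map $z\mapsto z_\gamma$ induces an isomorphism $\gr_U^\gamma\otimes\mathcal K\to E_\gamma\otimes\mathcal K$.
\end{prop}
\begin{proof}
We first construct $\vartheta$-stable lattices at $q=\infty$. The $\Q[t]$-module $L_{pol}=L\cap\bigoplus_\gamma E_\gamma$ is free and stable under $a$, and its completion is $L$. Define the degree of one of its elements to be the largest $\gamma$ with nonzero component. The associated graded module is finitely generated and torsion-free over $\Q[t]$, hence free. Lifting a homogeneous basis gives a basis $e_j$ of $L_{pol}$, of degrees $d_j$, such that
\[
\deg\sum_j h_j(t)e_j=\max_j(\deg h_j+d_j).
\]
Let $F_\lambda\subset\cE$ be the $\varpi$-adically closed $\cO$-span of the $e_j\otimes q^k$ with $k+d_j\leq\lambda$. Since $\deg(ae_j)\leq d_j+1$, it is stable under $\vartheta$.

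Modulo $\varpi$, the module $U^\gamma$ is a lattice in a vector space over a field of Laurent series. For large $\lambda$, the reductions of $F_\lambda$ and $U^\gamma$ together span this space. Their intersection is finite dimensional and generates the reduction of $U^\gamma$.

By $\varpi$-adic completeness, $F_\lambda\oplus U^\gamma\to\cE$ is then surjective. Its kernel $Z=F_\lambda\cap U^\gamma$ is a finite free $\cO$-module whose reduction is the above intersection. It is stable under $\vartheta$, and it generates $U^\gamma$ over $\cO[[q]]$ by Nakayama's lemma.

Filter $Z$ by its intersections with the $U^{\gamma'}$. By Proposition \ref{prop:U}(a), the eigenvalues of $\vartheta$ on $Z\otimes\mathcal K$ have the form $\varpi\gamma'$ with $\gamma'\geq\gamma$. By \eqref{eq:comp}, we get $Z\subset\bigoplus_{\gamma'\geq\gamma}E_{\gamma'}\otimes\mathcal K$. Since $Z$ generates $U^\gamma$, the first claim follows.

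The generalized $\varpi\gamma$-eigenspace of $Z\otimes\mathcal K$ is contained in $E_\gamma\otimes\mathcal K$ and surjects onto $\gr_U^\gamma\otimes\mathcal K$. So the map in the second claim is injective. Summed over $0\leq\gamma<1$, both sides have dimension $\mu$, so it is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Q}]
(a) By Propositions \ref{prop:U}(a) and \ref{prop:rigid}, and by \eqref{eq:comp}, the operators $N_{b\gamma}$ and $\varpi N_\gamma$ are conjugate over $\mathcal K$.

(b) Suppose that $x\notin V^{w/2}+tL$, and choose $\gamma_0\leq w/2$ with $L\subset V^{\gamma_0}$. Choose a $\Q$-linear form $\psi$ on $V^{\gamma_0}$ that kills $V^{w/2}+tL$ and has $\psi(x)=1$. Extend it by zero on the $E_\gamma$ with $\gamma<\gamma_0$. The finite sum $\tilde\psi(z)=\sum_\gamma\psi(z_\gamma)$ defines an $\cO$-linear map $\cE\to\mathcal K$. It kills $U^{w/2}$ by Proposition \ref{prop:rigid}. For $x'\in L$ we have
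\[
\tilde\psi\Big(x'\otimes\sum_kh_kq^k\Big)=\sum_{k\leq0}h_k\varpi^{-k}\psi(t^kx')\in\cO .
\]
Thus $\tilde\psi(U^{w/2}+\varpi\cE)\subset\varpi\cO$, while $\tilde\psi(x\otimes1)=1$. This contradicts Proposition \ref{prop:U}(b).
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:pos}}
By \cite[Lemma 1.3]{Che}, we may replace a smooth proper category by the endomorphism algebra $A$ of a generator. By To\"en's theorem \cite{To}, in the form \cite[Theorem 5.2]{Che}, such an algebra comes from a smooth proper algebra over a finitely generated subring of the ground field.

\begin{proof}[Proof of Theorems \ref{thm:main}(i) and \ref{thm:pos}]
\emph{Step 1: number fields.} Suppose first that $A$ is defined over $\Q$. By Theorem \ref{thm:Q}(a), Galois conjugate eigenvalues of the monodromy of $\vartheta$ have the same Jordan blocks. This monodromy is therefore conjugate to a direct sum of companion matrices of powers of cyclotomic polynomials. By \eqref{eq:shift}, it differs from the monodromy of $\nabla$ by the sign $(-1)^i$. This proves Theorem \ref{thm:main}(i).

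For Theorem \ref{thm:pos}, Lemma \ref{lem:rad} lets us apply Theorem \ref{thm:Q}(b) with $w=i-\ell$, and with $w=i-\ell+\delta$ if $\ell\geq1$. By \eqref{eq:shift}, order $w/2$ for $\vartheta$ is order $(w-i)/2$ for $\nabla_{t\partial_t}$, as required.

A smooth proper algebra over a number field $k$ is also smooth and proper over $\Q$. Since $k/\Q$ is \'etale, restricting scalars does not change the Hochschild and cyclic homologies, the length filtration or the connection. The multiplicity of each Jordan block is multiplied by $[k:\Q]$. So both statements hold over $k$, as does Proposition \ref{prop:phi}(a).

\emph{Step 2: specialization.} Let $A$ be defined over $\C$. Spread out $A$, and a cycle of length $\leq\ell$ representing $x$, over a finitely generated ring $R\subset\C$. After localizing, $R$ is regular and $HH_*(A_R)$ is free. The Hochschild complex is then homotopy equivalent to its homology \cite[Section 5, Claim 1]{Che}. So the transferred complex $(HH_*(A_R)[[t]],d_{eq})$ commutes with every base change.

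The closed points of $\operatorname{Spec}(R\otimes\Q)$ are dense, and their residue fields are number fields. By Step 1, $d_{eq}$ vanishes at each of them, so $d_{eq}=0$. Thus $L_R=HH^-_*(A_R)$ is free with $L_R/t=HH_*(A_R)$, and it commutes with base change together with its connection.

Choose a basis $f_j$ over $\operatorname{Frac}(R)$ as in the proof of Proposition \ref{prop:U}. After localizing $R$, it is a basis of $L_R[1/t]$. It then describes the $V$-filtration and the Jordan form of the monodromy both over $\C$ and at every closed point of $\operatorname{Spec}(R\otimes\Q)$. This gives Theorem \ref{thm:main}(i).

Finally, let $V'$ be the step of the $V$-filtration appearing in Theorem \ref{thm:pos}, and take $\gamma_0\ll0$. The $R$-module $V^{\gamma_0}/(V'+tL_R)$ is finitely generated and commutes with base change, and we may assume it is free. The image of a lift of $x$ in this module vanishes at a dense set of points by Step 1. Hence it is zero.
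\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Choose $A$ as in Lemma \ref{lem:length}. Theorem \ref{thm:pos} gives $L=(L\cap V^{>-n/2})+tL$, so $L\subset V^{>-n/2}$ by Nakayama's lemma. The same inclusion holds for the lattice $L'$ of $A^{op}$.

The Mukai pairing is flat and identifies $L$ with the dual lattice of $L'$. By flatness, $\langle V^{n/2-1},L'\rangle$ consists of Laurent series of order $>-1$, so it lies in $\C[[t]]$. Hence $V^{n/2-1}\subset L$. In particular $V^{n/2}\subset tL$, so all spectral numbers are less than $n/2$.
\end{proof}

\begin{proof}[Proof that the range is optimal]
The $\mu_m$-equivariant matrix factorizations of $x^m$ form the $\Z/2$-folding of the derived category of the quiver $A_{m-1}$ \cite{Tak}. This category has diagonal dimension $\leq1$, since the path algebra has a two-term projective bimodule resolution. Apply the forgetful functor to both factors of this resolution. The result is a two-term resolution, by external products, of the kernel of $\bigoplus_{g\in\mu_m}g^*$ on $\MF(x^m)$. That kernel has the diagonal as a summand, so $\Ddim\MF(x^m)\leq1$.

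Taking tensor products gives $\Ddim\MF(x_1^m+\dots+x_n^m)\leq n$. By \cite[Theorem 1.1]{Sh2}, the lattice $L$ of $\MF(W)$ is $H^n(\Omega^\bullet[[t]],td-dW)$, with connection $\partial_t+W/t^2-n/(2t)$. For the Fermat polynomial, the forms $\prod_jx_j^{k_j-1}dx_j$ with $0<k_j<m$ are a basis of eigenvectors of $\nabla_{t\partial_t}$, with eigenvalues $\sum_jk_j/m-n/2$. Given a rational number $\alpha\in(-n/2,n/2)$, choose $m$ and $k_j$ with $k_j/m=\alpha/n+1/2$ for all $j$.
\end{proof}

\begin{rmk}
Theorem \ref{thm:main}(ii) can be read as a lower bound for the diagonal dimension. For example, $\Ddim\MF(x_1^m+\dots+x_n^m)=n$ for $m>2n$. The monodromy is semisimple here, so its Jordan blocks give no information. A smooth projective curve of positive genus has spectral numbers $\pm1/2$, so its diagonal dimension is at least $2$. This recovers, over $\C$, a theorem of Olander \cite{Ola}.
\end{rmk}

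\begin{rmk}
Theorem \ref{thm:main}(i) produces a monodromy invariant lattice, but not a canonical one. It does not construct the Betti structure predicted in \cite{KKP}.
\end{rmk}

\section{Proof of Theorem \ref{thm:counter}}
Fix an integer $r$ with $0<8/r<1-\rho$. Thompson's group $F$ has a classifying space $Y$ with finite skeleta \cite{BG}. The ring $H^*(Y;\Q)$ is the tensor product of an exterior algebra on two classes of degree $1$ with a polynomial algebra on an integral class of degree $2$ \cite{Br}. Let $\omega\in H^4(Y;\Z)$ be the square of the latter class.

Since $\omega$ is not a zero divisor, cap product with it is surjective on $H_*(Y;\C)$. So we can choose nonzero classes
\[
c_k\in H_{4k}(Y;\C)\quad(k\geq0),\qquad\omega\cap c_k=c_{k-1},\qquad c_{-1}=0 .
\]
Let $X\to Y$ be the principal $K(\Z,3)$-bundle with class $\omega$. Choose a finite simplicial complex $Y'$ with an $(r+1)$-connected map to $Y$, and let $X'\to Y'$ be the pullback of $X$. The chain algebras
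\[
A_+=C_*(\Omega X';\C)\longrightarrow B_+=C_*(\Omega X;\C)
\]
are connective dg algebras over $K_+=C_*(K(\Z,2);\C)\simeq\C[\beta]$. Write $HC^-$ for negative cyclic homology over $K_+$. It carries the operator $\partial$ of Section 2.1. We set
\[
\mathcal S=\mathrm{Perf}\big(A_+[\beta^{-1}]\big).
\]

\begin{lemma}\label{lem:cpt}
Up to idempotent completion, $\mathcal S$ is the quotient of a smooth proper category $\mathcal D$ by a thick subcategory $\mathcal N$ with a single generator. In particular, $\mathcal S$ is smooth and $\mathcal N$ is proper.
\end{lemma}
\begin{proof}
The space $Y'$ is the groupoid completion of its face poset. Pulling $X'$ back to this poset gives an $\infty$-category whose mapping spaces are empty or $K(\Z,2)$-torsors, and whose groupoid completion is $X'$. Take chains and invert $\beta$. The result is a finite directed category whose morphism complexes are $0$ or $\C[\beta^{\pm1}]$. Its category $\mathcal D$ of perfect modules is smooth and proper.

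Groupoid completion inverts the finitely many arrows of the poset. Take $\mathcal N$ to be generated by the sum of their cones. The last claim holds because smoothness passes to quotients and properness to full subcategories.
\end{proof}

The next lemma is a degree $4$ analogue of Yamashita's computation for group algebras twisted by a $2$-cocycle \cite{Yam}.

\begin{lemma}\label{lem:B}
The Hochschild complex of $B_+$ over $K_+$ has a direct summand $H_*(Y)[\beta]$ with trivial circle action. In $HC^-(B_+)$ we have $\partial c_k=\beta c_{k-1}$, after changing the signs of the $c_k$ if necessary.
\end{lemma}
\begin{proof}
The algebra $B_+$ is graded by the group $F$. So its Hochschild complexes split over conjugacy classes, compatibly with $\partial$. We use the summand of the identity element.

Over $\C$, the Hochschild complex of $B_+$ is the chain complex of the free loop space $\mathcal LX$ \cite{Goo}. It is a module over $C_*(\mathcal LK(\Z,3))\simeq\Omega^\bullet_{\C[\beta]}$. As $Y$ is aspherical, the component of contractible loops in $\mathcal LY$ is equivalent to $Y$. Its preimage in $\mathcal LX$ is $X\times_{K(\Z,3)}\mathcal LK(\Z,3)$, with the circle acting on the second factor.

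The generator of $H_3(K(\Z,3))$ maps to $\pm d\beta$. Our summand of the negative cyclic complex over $\C$ is therefore, up to the sign of $\omega$,
\[
\big(H_*(Y)\otimes\Omega^\bullet_{\C[\beta]}[[u]],\ u\,d_{dR}+d\beta\cdot(\omega\cap-)\big).
\]
Base change along $\Omega^\bullet_{\C[\beta]}\to K_+$ gives $H_*(Y)[\beta]$ with trivial action.

For $c\in H_*(Y)$, the finite sum $\exp(-u^{-1}\beta\,\omega\cap)c$ is a cycle of the periodic complex over $\C$. Since $D$ is $\C$-linear, \eqref{eq:cartan} shows that its image over $K_+$ is killed by $\partial$. The Leibniz rule then gives $\partial c=\beta\,\omega\cap c$. This holds before inverting $u$, because the summand has no $u$-torsion.
\end{proof}

To move the classes $c_k$ to $A_+$, we use a quantitative form of Goodwillie's nil-invariance argument \cite{Goo}.

\begin{lemma}\label{lem:good}
For $i\geq0$, the kernel and cokernel of $HC^-_{i'}(A_+)\to HC^-_{i'}(B_+)$ are killed by $u^{\lfloor i/r\rfloor}$ whenever $i'\leq i$.
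\end{lemma}
\begin{proof}
Up to quasi-isomorphism, $B_+$ is obtained from $A_+$ by freely adjoining generators of degree $\geq r$. Let $C$ be the cone of the map of Hochschild complexes, and filter it by the number $j\geq1$ of new generators. The $j$-th graded piece lies in degrees $\geq rj$.

Apply \eqref{eq:cartan} to the weight derivation of the associated graded algebra. This shows that $ju$, and hence $u$, is null-homotopic on the homotopy orbits of the $j$-th piece. So $u^{\lfloor i/r\rfloor}$ kills $\pi_{i'}C_{hS^1}$ for $i'\leq i$.

Since $r>2$, the towers of these groups under $u$ are pro-zero. Thus $C^{tS^1}=0$ and $C^{hS^1}\simeq\Sigma C_{hS^1}$. The long exact sequence gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Put $s_k=\lfloor4k/r\rfloor$. By Lemma \ref{lem:good}, $u^{s_k}c_k$ lifts to a negative cyclic cycle $c_k'$ of $A_+$. By Lemmas \ref{lem:B} and \ref{lem:good}, the cycle $\partial c_k'-\beta u^{s_k-s_{k-1}}c'_{k-1}$ becomes a boundary after multiplication by $u^{s_k}$. Here $c'_{-1}=0$.

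Consider the degree $0$ cycles $w_k=u^{2k-s_k}c_k'$ of the periodic complex $CC((t))$ of $A_+[\beta^{-1}]$. In degree $0$ we have $\nabla_{\partial_t}=u^{-2}\beta^{-1}\partial$. Hence
\begin{equation}\label{eq:w}
w_k\in t^{2k-s_k}CC[[t]],\qquad
\nabla_{\partial_t}w_k-w_{k-1}\in(b+uB)\big(t^{2k-2s_k-2}CC[[t]]\big).
\end{equation}
Let $E$ be a connection with slopes $\leq\rho$, and let $f$ be a cyclic vector of its dual. The linear form $f_k=(-\nabla_{\partial_t})^kf$ has a pole of order at most $(1+\rho)k+O(1)$. Since $1+\rho<2-8/r$, the series
\[
\Psi(e)=\sum_{k\geq0}f_k(e)\,w_k\qquad(e\in E)
\]
converges to a cycle. The primitives in \eqref{eq:w}, multiplied by $f_k(e)$, also form a convergent series. Together with $\partial_t(f_k(e))=f_k(\nabla_{\partial_t}e)-f_{k+1}(e)$, this shows that $\nabla_{\partial_t}\Psi(e)-\Psi(\nabla_{\partial_t}e)$ is a boundary. So $\Psi$ defines a horizontal $\C((t))$-linear map $E\to HH^{per}_*(\mathcal S)$.

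Map $\Psi(e)$ to the summand $H_*(Y)((t))$ of the periodic cyclic homology of $B_+[\beta^{-1}]$. Its image is $\sum_kf_k(e)t^{2k}c_k$. The $c_k$ are linearly independent and the $f_k$ span the dual of $E$, so this vanishes only when $e=0$. This proves the theorem for $\mathcal S$.

For $\mathcal N$, use Lemma \ref{lem:cpt} and Keller's localization sequence \cite{Kel}. The boundary map
\[
HH^{per}_{even}(\mathcal S)\to HH^{per}_{odd}(\mathcal N)
\]
commutes with $\vartheta$, since $\partial$ is a natural chain map. Its kernel is a quotient of $HH^{per}_{even}(\mathcal D)$, and so has some finite rank $h$. Embed $E^{\oplus(h+1)}$ in the source. At least one copy of $E$ meets the kernel trivially, and this copy embeds in the target.

By \eqref{eq:shift}, passing from $\vartheta$ to $\nabla_{t\partial_t}$ on the target twists by a regular connection of rank one. This twist permutes the connections with slopes $\leq\rho$, so all of them occur.
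\end{proof}

\end{document}
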